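\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Sc}{\mathcal S}
\newcommand{\ii}{\mathrm i}
\newcommand{\rid}{\rho_{\mathrm{id}}}
\newcommand{\rst}{\rho_{\mathrm{st}}}

\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\title{Sharp Rates for Manifold Estimation under Centered Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a $d$-dimensional manifold of smoothness $\beta\ge2$ and reach at least one from $n$ noisy observations. The noise is conditionally centered, its length is at most $M$, its tangent component is at most $Mb$, and its law is otherwise arbitrary. We prove that, for all $M<1$ and $b\le1$, the minimax Hausdorff risk is of order
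\[
M^\beta\vee(M^2b)^{\frac{\beta}{\beta+1}}\vee\Big(\frac{\log n}{n}\Big)^{\frac\beta d}\vee\Big(\frac{M^2\log n}{n}\Big)^{\frac{\beta}{2\beta+d}},
\]
with constants free of the ambient dimension. We also find the minimax rates for the tangent spaces and for the unobserved points. The upper bounds come from a polynomial-time procedure that does not use $M$ or $b$. The first two terms are caused by explicit pairs of manifolds that generate the same law of observations. These pairs show that the rate stated by Puchkin and Spokoiny for $\beta=2$ fails on a part of its stated range. Wherever that rate is attainable, we obtain it under weaker assumptions. The case $b=0$ closes the gap between the bounds of Aamari and Levrard.
\end{abstract}

\section{Introduction}

Manifold learning starts from the premise that a cloud of points in $\R^D$ is concentrated near a manifold of a much smaller dimension $d$. If the points lie exactly on the manifold, its recovery is well understood. The minimax rate in the Hausdorff distance $d_H$ for $\C^2$ manifolds is $(\log n/n)^{2/d}$ \citep{gppvw12b,kz15}, and computable estimators attain it \citep{al18,divol21}. For $\C^k$ manifolds, local polynomials give $(\log n/n)^{k/d}$ \citep{al19}. Much is also known when the noise law has a prescribed form, such as uniform on normal fibers \citep{gppvw12a}, uniform on a tube \citep{as21,as25}, or Gaussian \citep{gppvw12b,filn19,ysly23,ly26}. In regression, by contrast, one needs only that the noise is centered and not too large. This paper determines what can be achieved for manifolds under the same kind of assumption.

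We observe independent copies $Y_1,\dots,Y_n$ of
\begin{equation}\label{model}
Y=X+\eps,
\end{equation}
where $X$ lies on an unknown manifold $\M^*$ of reach at least one. Let $\Pi(x)$ be the orthogonal projector onto the tangent space at $x$. We assume that $\E(\eps\mid X)=0$, $\|\eps\|\le M$ and $\|\Pi(X)\eps\|\le Mb$. The targets are $\M^*$, the unobserved points $X_i$, and the projectors $\Pi(X_i)$.

Two earlier papers treat this model. \citet{al19} considered orthogonal noise, $b=0$, and $\C^k$ manifolds. They obtained the upper bound $(\log n/n)^{k/d}\vee M$ for $M\lesssim(\log n/n)^{1/d}$, and the lower bound $n^{-k/d}\vee(M/n)^{k/(k+d)}$. These bounds separate as soon as the noise matters. \citet{ps22} introduced the parameter $b$ and proposed a structure-adaptive estimator. For $\C^2$ manifolds and a Lipschitz density of $X$, their Theorem~2 states the bound
\begin{equation}\label{ps_rate}
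d_H(\widehat\M,\M^*)\lesssim M^2b^2\vee\Big(\frac{D\log n}n\Big)^{\frac2d}\vee\Big(\frac{DM^2\log n}n\Big)^{\frac2{d+4}}
\end{equation}
under the restrictions
\begin{equation}\label{ps_range}
M\lesssim n^{-\frac2{3d+8}},\qquad M^3b^2\lesssim\Big(\frac{D\log n}n\Big)^{\frac4d}\vee\Big(\frac{DM^2\log n}n\Big)^{\frac4{d+4}}.
\end{equation}

We find the minimax rates for every smoothness $\beta\ge2$, with no condition linking $M$, $b$, $D$ and $n$, and with no smoothness of the density. They are governed by one scale,
\begin{equation}\label{rho}
\rho=\rid\vee\rst,\qquad
\rid=M\vee(M^2b)^{\frac1{\beta+1}},\qquad
\rst=\Big(\frac{\log n}n\Big)^{\frac1d}\vee\Big(\frac{M^2\log n}n\Big)^{\frac1{2\beta+d}}.
\end{equation}
We construct estimates such that, with high probability and in expectation,
\begin{equation}\tag{Theorem \ref{th_upper}}
\begin{gathered}
d_H(\widehat\M,\M^*)\lesssim\rho^\beta,\qquad
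\max_i\|\widehat X_i-X_i\|\lesssim Mb+\rho^\beta,\\
\max_i\|\widehat\Pi_i-\Pi(X_i)\|\lesssim Mb+\rho^{\beta-1}.
\end{gathered}
\end{equation}
Theorem~\ref{th_lower} shows that all three bounds are optimal, except that the trivial estimate $Y_i$ of $X_i$ is better when $M\ll\rho^\beta$.

The scale $\rid$ does not decrease with $n$. We exhibit two manifolds that generate exactly the same law of $Y$, although
\begin{equation}\tag{Theorem \ref{th_id}}
d_H(\M,\M^\circ)\gtrsim\rid^\beta.
\end{equation}
For $\beta=2$ this distance is $M^2$ under orthogonal noise and $M^{4/3}$ under general centered noise. Consequently, \eqref{ps_rate} cannot hold on the whole range \eqref{ps_range}. For $\beta=2$ and isotropic noise the term $M^{4/3}$ disappears. Then the rate \eqref{ps_rate} with $b=1$ does hold, for all $M<1$ and without the factors $D$ (Theorem~\ref{th_iso}).

Our arguments build on several earlier ideas. Alternating between estimating a structure and using it at a smaller bandwidth is the structural adaptation of \citet{hjps01}, brought to manifolds by \citet{ps22}. \citet{as21,as25} iterate local polynomial fits to remove the bias caused by a tilted frame when the sample is uniform on a tube. We keep the frame fixed and correct each observation along its own estimated normal. Our stopping rule is in the spirit of \citet{lepski91}. Finally, when $b=0$, the manifold is a principal manifold of $Y$ in the sense of \citet{hs89}, and \citet{ds96} found that a rotation-invariant planar law can have oscillating principal curves. Theorem~\ref{th_id} gives an explicit form of this phenomenon, with the largest possible amplitude, and extends it to tangential noise.

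Section~\ref{sec_model} lists the assumptions and Section~\ref{sec_alg} defines the estimator. Section~\ref{sec_theory} states the results and compares them with earlier ones. They are proved in Section~\ref{sec_proofs}, with the proofs of the lemmas given in the appendices.

\section{Model Assumptions}\label{sec_model}

We write $\B(x,r)$ for a closed Euclidean ball, $\nabla g$ for the differential of a map $g$, and $\|\cdot\|$ for Euclidean and operator norms. Fix $\beta\ge2$ and let $\ell=\lceil\beta\rceil-1$. The norm $\|g\|_{\C^\beta}$ is the sum of $\max_{j\le\ell}\sup\|\nabla^jg\|$ and the H\"older constant of $\nabla^\ell g$ with exponent $\beta-\ell\in(0,1]$.

The reach of a closed set is the largest $\varkappa$ such that every point at distance less than $\varkappa$ from the set has a unique nearest point in it. We take a known lower bound on the reach as the unit of length. For a general lower bound $\varkappa$, divide all lengths, including $M$ and $b$, by $\varkappa$.

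\begin{itemize}
\item[(A1)] $\M^*\subset\R^D$ is a compact connected $\C^2$ submanifold without boundary, of dimension $1\le d<D$ and reach at least $1$. For each $x\in\M^*$ there is a map $\Psi_x$ from $\B(0,1/\Lambda)\subset\R^d$ to $\M^*$ such that $\Psi_x(0)=x$, $\nabla\Psi_x(0)$ is an isometric embedding, and $\|\Psi_x-x\|_{\C^\beta}\le\Lambda$.
\item[(A2)] $X$ has a density $p$ with respect to the volume measure of $\M^*$, and $0<p_0\le p\le p_1$.
\item[(A3)] For some $M\in[0,1)$ and $b\in[0,1]$, almost surely,
\[
\E(\eps\mid X)=0,\qquad\|\eps\|\le M,\qquad\|\Pi(X)\eps\|\le Mb.
\]
\end{itemize}

Condition (A1) is a H\"older version of the class of \citet{al19}. For $\beta=2$ the maps $\Psi_x$ exist automatically with $\Lambda=8$ (Appendix~\ref{app_graph}). So for $\beta=2$ our class contains that of \citet{ps22}.

We use two known facts about the reach. By \citet[Theorem 4.18]{f59}, a closed submanifold has reach at least $\varkappa$ if and only if all its points $x,y$ satisfy
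\begin{equation}\label{federer}
\|(I-\Pi(x))(y-x)\|\le\frac{\|y-x\|^2}{2\varkappa}.
\end{equation}
In this case, by \citet{blw19} (see also \citealp[Proposition 3]{ps22}),
\begin{equation}\label{variation}
\|\Pi(x)-\Pi(y)\|\le\|x-y\|/\varkappa.
\end{equation}

\section{A Noise-adaptive Manifold Estimator}\label{sec_alg}

Fix an observation $Y_i$ and a rough estimate $T$ of the tangent space near it. Use coordinates in $T\times T^\perp$ with the origin at $Y_i$, identify $T$ with $\R^d$ by an orthonormal basis, and write $Y_j=(u_j,v_j)$. Locally, $\M^*$ is the graph of a function $f$, and $X_j=(x_j,f(x_j))$. A regression of $v_j$ on $u_j$ is biased, because the normal noise leaks into the covariate $u_j$.

Given a current polynomial approximation $P$ of $f$ and a guess $z$ of $x_j$, define
\[
F_{P,j}(z)=u_j+\nabla P(z)^\top\big(v_j-P(z)\big),\qquad R_{P,j}(z)=v_j-\nabla P(z)(u_j-z).
\]
A fixed point of $F_{P,j}$ is the foot of a perpendicular from $Y_j$ to the graph of $P$, so $F_{P,j}(z)$ is an updated guess of $x_j$. The value $R_{P,j}(z)$ is the response $v_j$, moved to the location $z$ along the current tangent plane. Algorithm~\ref{alg} alternates these corrections with a polynomial fit and halves the bandwidth at each step.

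The procedure takes $d$, $\beta$ and a small constant $\gamma$ as inputs. Put
\[
K=\lceil\log_2n\rceil,\qquad h_k=\gamma2^{-k},\qquad\eta_k=\gamma^{3/2}2^{-\beta k},\qquad\K(t)=(1-\|t\|)_+.
\]
Let $I_1=\{1,\dots,\lfloor n/2\rfloor\}$ and let $I_2$ contain the remaining indices. For a polynomial $P(x)=\sum_{|\alpha|\le\ell}c_\alpha x^\alpha$ with $c_\alpha\in T^\perp$, set $\|P\|_h=\sum_\alpha h^{|\alpha|}\|c_\alpha\|$.

\begin{algorithm}[ht]
\caption{Local fit at the observation $Y_i$}\label{alg}
\begin{algorithmic}[1]
\State Let $T$ be spanned by $d$ leading eigenvectors of $\sum(Y_j-Y_i)(Y_j-Y_i)^\top$, where the sum is over $j\in I_1$ with $\|Y_j-Y_i\|\le\gamma$. Set $P_0=0$ and $z_j^{(0)}=u_j$.
\For{$k=0,\dots,K-1$}
\State Let $J_k=\{j\in I_2\setminus\{i\}:\|Y_j-Y_i\|\le2h_k\}$.
\State Among polynomials $P$ of degree at most $\ell$, let $P_{k+1}$ minimize
\[
\sum_{j\in J_k}\K\big(z_j^{(k)}/h_k\big)\,\big\|R_{P_k,j}(z_j^{(k)})-P(z_j^{(k)})\big\|^2.
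\]
\State If the minimizer is not unique, or $\|P_{k+1}-P_k\|_{h_k}>2\eta_k$, discard it and leave the loop.
\State Set $z_j^{(k+1)}=F_{P_k,j}(z_j^{(k)})$ for $j\in J_k$.
\EndFor
\State Let $\widehat P_i$ be the last retained polynomial. Apply $F_{\widehat P_i,i}$ successively $K$ times, starting from $0$, and call the result $\widehat z_i$.
\State \Return $\widehat X_i=(\widehat z_i,\widehat P_i(\widehat z_i))$, the projector $\widehat\Pi_i$ onto the graph of $\nabla\widehat P_i(\widehat z_i)$, and the patch $\Gamma_i=\{(z,\widehat P_i(z)):\|z\|\le\gamma\}$.
\end{algorithmic}
\end{algorithm}

A patch is accurate only up to a distance from $\widehat X_i$ that depends on the unknown noise. We therefore trim the patches by a rule that needs no radius:
\begin{equation}\label{mhat}
\widehat\M=\bigcup_{i=1}^n\Big\{y\in\Gamma_i:\ \|y-\widehat X_i\|\le2\min_j\|y-\widehat X_j\|\Big\}.
\end{equation}
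For fixed $d$ and $\beta$, the $n$ local fits take $O(n^2D^2+nD^3+n^2D\log n)$ operations.

\section{Theoretical Properties}\label{sec_theory}

In the upper bounds, $\lesssim$ hides a factor that depends only on $d,\beta,\Lambda,p_0,p_1$ and $\gamma$. The scales $\rho$, $\rid$ and $\rst$ are those of \eqref{rho}.

\begin{Th}\label{th_upper}
There are $\gamma_0,C>0$, depending only on $d,\beta,\Lambda,p_0,p_1$, with the following property. Let $0<\gamma\le\gamma_0$ and $n\ge3$, and assume {\rm(A1)--(A3)}. Then, with probability at least $1-Cn^{-\beta}$,
\[
d_H(\widehat\M,\M^*)\lesssim\rho^\beta,\qquad
\max_{i\le n}\|\widehat X_i-X_i\|\lesssim Mb+\rho^\beta,\qquad
\max_{i\le n}\|\widehat\Pi_i-\Pi(X_i)\|\lesssim Mb+\rho^{\beta-1}.
\]
The same bounds hold in expectation.
\end{Th}

\begin{Rem}\label{rem_clip}
If $M$ is known, one may project $\widehat X_i$ onto the ball $\B(Y_i,M)$, which contains $X_i$. The second bound then becomes $Mb+(M\wedge\rho^\beta)$.
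\end{Rem}

\begin{Rem}
The set $\widehat\M$ is a union of patches. A nearly closest member of the class (A1) is a manifold with the same Hausdorff rate. We make no claim about the cost of computing it.
\end{Rem}

The next result shows that $\rid$ cannot be removed, even if the law of $Y$ is known exactly.

\begin{Th}\label{th_id}
There are $\Lambda,p_0,p_1,c>0$, depending only on $d$ and $\beta$, with the following property. For every $M\in(0,1)$ and $b\in[0,1]$ there are two models $(\M,X,\eps)$ and $(\M^\circ,X^\circ,\eps^\circ)$ in $\R^{d+1}$, defined on one probability space and satisfying {\rm(A1)--(A3)}, such that $X+\eps=X^\circ+\eps^\circ$ and
\[
d_H(\M,\M^\circ)\ge c\rid^\beta,\qquad\E\|X-X^\circ\|\ge c\rid^\beta,\qquad\E\|\Pi(X)-\Pi^\circ(X^\circ)\|\ge c\rid^{\beta-1}.
\]
Here $\Pi$ and $\Pi^\circ$ are the tangent projectors of $\M$ and $\M^\circ$.
\end{Th}

\begin{Th}\label{th_lower}
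Let $\Lambda$, $1/p_0$, $p_1$ and $n$ exceed constants that depend only on $d$ and $\beta$. Then, for all $D>d$, $M\in[0,1)$ and $b\in[0,1]$,
\begin{align*}
\inf\sup\E\,d_H(\widehat\M,\M^*)&\ge c\rho^\beta,\\
\inf\sup\E\max_{i\le n}\|\widehat X_i-X_i\|&\ge c\big(Mb+(M\wedge\rho^\beta)\big),\\
\inf\sup\E\max_{i\le n}\|\widehat\Pi_i-\Pi(X_i)\|&\ge c\big(Mb+\rho^{\beta-1}\big),
\end{align*}
where $c=c(d,\beta)>0$. The infima are over all estimators and the suprema are over all models satisfying {\rm(A1)--(A3)}.
\end{Th}

\begin{Rem}\label{rem_lip}
All manifolds used for Theorems~\ref{th_id} and~\ref{th_lower} are infinitely smooth and lie in a fixed ball. The densities of $X$ are Lipschitz, with a constant depending only on $d$ and $\beta$. So both theorems also hold in the smaller class of \citet{ps22}.
\end{Rem}

Theorem~\ref{th_upper}, Remark~\ref{rem_clip} and Theorem~\ref{th_lower} determine the three minimax risks up to constant factors. In particular, the manifold can be estimated consistently over the class if and only if $M\to0$.

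Consider first orthogonal noise and an integer $\beta=k$. This is the tubular noise model of \citet{al19}. Its minimax Hausdorff rate is
\[
\begin{cases}
(\log n/n)^{k/d},&M\le(\log n/n)^{k/d},\\
(M^2\log n/n)^{k/(2k+d)},&(\log n/n)^{k/d}\le M\le(\log n/n)^{1/(2k+d-2)},\\
M^k,&M\ge(\log n/n)^{1/(2k+d-2)}.
\end{cases}
\]
Outside the first regime, neither the earlier upper bound $M$ nor the earlier lower bound $(M/n)^{k/(k+d)}$ is sharp.

Next let $\beta=2$. The minimax Hausdorff rate is
\begin{equation}\label{rate2}
M^2\vee(M^2b)^{2/3}\vee\Big(\frac{\log n}n\Big)^{\frac2d}\vee\Big(\frac{M^2\log n}n\Big)^{\frac2{d+4}}.
\end{equation}
For fixed $D$ and $M\to0$, it agrees with \eqref{ps_rate} exactly when $M^2(M+b)\lesssim\rst^3$. This means $M\lesssim(\log n/n)^{1/(d+2)}$ if $b=0$, and $M\lesssim(\log n/n)^{3/(2d+2)}$ if $b=1$. In this range Theorem~\ref{th_upper} removes from \eqref{ps_rate} the factors $D$ and the Lipschitz condition on the density, and it needs no bandwidth tuned to $M$. It also replaces the term $(D\log n/n)^{2/(d+2)}$ in the denoising bound of \citet[Theorem 1]{ps22} by $\rst^2$. Their lower bound for the last term of \eqref{rate2} assumes $b\gtrsim\rst$, while ours holds for $b=0$.

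In the remaining part of the range \eqref{ps_range}, no estimator satisfies \eqref{ps_rate} uniformly over the class. For example, take $D=d+1$, $b=0$ and $M=n^{-2/(3d+8)}$. Then \eqref{ps_range} holds, and the right-hand side of \eqref{ps_rate} is $M^3$ up to a logarithm. But Theorem~\ref{th_id} gives two indistinguishable manifolds at distance $cM^2$. Likewise, for $b=1$ and $M=n^{-4/(3d+4)}$, the bound \eqref{ps_rate} is $M^{3/2}$ up to a logarithm, while the true rate is $M^{4/3}$. The initial projectors required by \citet{ps22} do not affect this conclusion, since their Proposition~1 computes them from the sample.

The discrepancy can be traced to the proof of Proposition~2(c) of that paper. There a cancellation bound for a fixed vector (their Lemma~8) is applied to a vector $v_{ij}$ that depends on the integration variable $X_j$. Without the cancellation, the computation bounds the bias at bandwidth $h$ by $M^2+M^2b/h$, up to a logarithm. Balancing this against $h^2$ gives the first two terms of \eqref{rate2}.

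The term $(M^2b)^{2/3}$ is due to dependence between the tangent and normal parts of the noise. It disappears under the condition
\begin{equation}\tag{A4}
\E\big((I-\Pi(X))\eps\ \big|\ X,\ \Pi(X)\eps\big)=0,
\end{equation}
which holds, for instance, if the law of $\eps$ given $X$ is rotation invariant.

\begin{Th}\label{th_iso}
Let $\beta=2$, and add {\rm(A4)} to {\rm(A1)--(A3)}. Then Theorems~\ref{th_upper} and~\ref{th_lower} hold with $\rho$ replaced by $M\vee\rst$, for the same estimator.
\end{Th}

As an illustration, let $\eps\sim\mathcal N(0,\sigma^2I_D)$ and condition on the event that all $\|\eps_i\|$ are at most $M=\sigma(\sqrt D+3\sqrt{\log n})$. If $M<1$ and $n\ge\sigma^{-(d+2)}$, then $\rst\le M$, and Theorem~\ref{th_iso} gives $d_H(\widehat\M,\M^*)\lesssim\sigma^2(D+\log n)$ with high probability. For fixed $D$, \citet{ysly23} reach $\sigma^2\log(1/\sigma)$ with $n\asymp\sigma^{-(d+3)}$, and \citet{ly26} reach $\sigma^2$ with $n\asymp\sigma^{-(3d+5)}$. Their estimators, unlike \eqref{mhat}, are smooth manifolds.

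\section{Proofs}\label{sec_proofs}

\subsection{Proof of Theorem \ref{th_upper}}\label{sec_upper}

Here and in Appendices~\ref{app_graph}--\ref{app_oracle}, the constants $c,C,C_0,r_0$ depend only on $d,\beta,\Lambda,p_0,p_1$. They do not depend on $\gamma$, which we take as small as needed in terms of them. We begin with the local geometry.

\begin{Lem}\label{lem_graph}
There is $r_0>0$ such that the following holds. Let $x\in\M^*$ and let $T$ be a $d$-dimensional subspace whose projector satisfies $\theta=\|\Pi_T-\Pi(x)\|\le1/4$. Then there is $g:T\cap\B(0,r_0)\to T^\perp$ with
\[
g(0)=0,\qquad\|\nabla g(0)\|\le2\theta,\qquad\sup\|\nabla g\|\le1,\qquad\|g\|_{\C^\beta}\le C,
\]
whose graph $\{x+u+g(u)\}$ lies in $\M^*$ and contains $\M^*\cap\B(x,r_0)$.
\end{Lem}

Taking $\theta=0$ and using (A2), we get
\begin{equation}\label{mass}
cr^d\le\p\big(X\in\B(x,r)\big)\le Cr^d,\qquad x\in\M^*,\ r\le r_0.
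\end{equation}
Hence $\M^*$ has $r$-nets of size at most $Cr^{-d}$. Being connected, it has diameter at most $C$.

\paragraph{Step 1: reductions.}
We have $\|P\|_{h_k}\le2^{\ell(s-k)}\|P\|_{h_s}$ for $s\ge k$. So the stopping rule guarantees, for every retained $P_k$ and every sample, that
\begin{equation}\label{telescope}
\|\widehat P_i-P_k\|_{h_k}\le\sum_{s\ge k}2^{\ell(s-k)}\,2\eta_s=(B-1)\eta_k,\qquad B=1+\frac2{1-2^{\ell-\beta}}.
\end{equation}
With $k=0$ this gives $\|\widehat P_i\|\le C\gamma^{3/2}$ and $\|\nabla\widehat P_i\|\le C\sqrt\gamma$ on $\B(0,\gamma)$. Since $(u_i,v_i)=0$, the map $F_{\widehat P_i,i}$ sends this ball into itself. Thus $\widehat X_i\in\widehat\M$ and $\Gamma_i\subset\B(Y_i,2\gamma)$, and all three losses are always at most $C$.

Therefore the theorem is trivial if $\rho>\gamma^2$. Moreover, $n^{-\beta}\le\rho^\beta$, so the bounds in expectation follow from those in probability. From now on $\rho\le\gamma^2$.

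\begin{Lem}\label{lem_count}
With probability at least $1-Cn^{-\beta}$, for $I\in\{I_1,I_2\}$, all $x\in\M^*$ and all $r\in[C_0\rho,r_0/3]$,
\begin{equation}\label{count}
1+cnr^d\le\#\{j\in I:X_j\in\B(x,r)\}\le Cnr^d.
\end{equation}
\end{Lem}

We work on this event. Put $\delta=Mb$. The rest of the proof uses only (A1), the independence of the pairs $(X_j,\eps_j)$, the bounds \eqref{count} for $r\le3\gamma$, and
\begin{equation}\label{used}
\begin{gathered}
\|\eps\|\le M,\qquad\|\Pi(X)\eps\|\le\delta,\qquad\|\E(\eps\mid X)\|\le\rho^\beta,\\
\delta\le M\le\rho,\qquad M\delta\le\rho^{\beta+1},\qquad M^2\log n\le n\rho^{2\beta+d},\qquad\rho\ge1/n.
\end{gathered}
\end{equation}
Let $k_*$ be the largest $k$ with $h_k\ge\rho/\gamma$. Then $0\le k_*\le K$. For $k\le k_*$, the numbers $h=h_k$ and $\eta=\eta_k$ satisfy
\begin{equation}\label{scales}
M\le\rho\le\gamma h,\qquad M\delta/h\le h^\beta\le\sqrt\gamma\,\eta,\qquad\eta\le\sqrt\gamma\,h.
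\end{equation}
Write $h_*=h_{k_*}$ and $\eta_*=\eta_{k_*}$. Since $h_*<2\rho/\gamma$, we have $\eta_*\lesssim\rho^\beta$ and $\eta_*/h_*\lesssim\rho^{\beta-1}$.

\paragraph{Step 2: the local regression problem.}
Fix $i$.

\begin{Lem}\label{lem_pca}
The subspace $T$ of Algorithm~\ref{alg} satisfies $\|\Pi_T-\Pi(X_i)\|\le C\gamma$.
\end{Lem}

Apply Lemma~\ref{lem_graph} at $X_i$ and move the origin to $Y_i$, recalling that $M\le\gamma^2$. We obtain a function $f$ on $T\cap\B(0,3\gamma)$ whose graph lies in $\M^*$ and contains $\M^*\cap\B(Y_i,3\gamma)$. It satisfies
\begin{equation}\label{chart}
\|f(0)\|\le2\gamma^2,\qquad\sup\|\nabla f\|\le C\gamma,\qquad\|f\|_{\C^\beta}\le C.
\end{equation}
Let $P^*$ be its Taylor polynomial of degree $\ell$ at $0$. If $\|X_j-Y_i\|\le3\gamma$, write $X_j=(x_j,f(x_j))$ and $\eps_j=(\eps_j',\eps_j'')\in T\times T^\perp$, and put
\[
\xi_j=\eps_j''-\nabla f(x_j)\eps_j'.
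\]
Note that $\|\xi_j\|\le2M$. The next lemma says that the guesses of $x_j$ improve geometrically, and that the corrected responses follow a regression model with errors $\xi_j$.

\begin{Lem}\label{lem_step}
Let $k\le k_*$, $h=h_k$, $\eta=\eta_k$ and $\|P-P^*\|_h\le B\eta$. Then
\begin{equation}\label{approx}
\|P(x)-f(x)\|+h\|\nabla P(x)-\nabla f(x)\|\le C\eta\qquad\text{for }\|x\|\le3h.
\end{equation}
If $\|Y_j-Y_i\|\le2h$ and $e=\|z-x_j\|\le h/2$, then
\begin{equation}\label{foot}
\|F_{P,j}(z)-x_j\|\le2\delta+2^{-\beta-1}(\eta+e).
\end{equation}
If, in addition, $e\le4\delta+\eta$, then
\begin{equation}\label{response}
\|R_{P,j}(z)-P^*(z)-\xi_j\|\le C\sqrt\gamma\,\eta.
\end{equation}
\end{Lem}

For $|\alpha|\le\ell$, let $\phi_\alpha(t)=\K(t)t^\alpha$. These functions are Lipschitz and bounded by one. We need concentration only for sums whose weights are evaluated at the true positions $x_j$.

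\begin{Lem}\label{lem_oracle}
Outside an event of probability at most $Cn^{-\beta}$, for all $i$, all $k\le k_*$ and all $|\alpha|\le\ell$,
\[
\Big\|\sum_{j\in J_k}\phi_\alpha(x_j/h_k)\,\xi_j\Big\|\le Cnh_k^{d+\beta}.
\]
\end{Lem}

We discard this exceptional event. The remaining argument is deterministic.

\paragraph{Step 3: induction over the bandwidths.}
We claim that, for every $k\le k_*$, the polynomial $P_k$ is retained and
\begin{equation}\label{induction}
\|P_k-P^*\|_{h_k}\le\eta_k,\qquad\|z_j^{(k)}-x_j\|\le4\delta+\eta_k\quad\text{for }j\in J_k.
\end{equation}
For $k=0$, \eqref{chart} gives $\|P^*\|_{h_0}\le C\gamma^2\le\eta_0$, and $\|u_j-x_j\|\le M\le\eta_0$.

Suppose that \eqref{induction} holds for some $k<k_*$. Write $h=h_k$, $\eta=\eta_k$ and $t_j=z_j^{(k)}/h$. By \eqref{scales}, $4\delta+\eta\le5\sqrt\gamma\,h$, so Lemma~\ref{lem_step} applies. By \eqref{foot},
\[
\|z_j^{(k+1)}-x_j\|\le2\delta+2^{-\beta-1}(4\delta+2\eta)\le4\delta+\eta_{k+1}\qquad\text{for }j\in J_k\supset J_{k+1}.
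\]

Next we bound from below the Gram matrix $G=\big(\sum_{j\in J_k}\K(t_j)t_j^{\alpha+\alpha'}\big)_{\alpha,\alpha'}$. Let $Q$ be a real polynomial of degree at most $\ell$ with a unit coefficient vector. By equivalence of norms, $|Q(t)|\ge2c$ at some $t\in\B(0,1/2)$, and $Q$ is $C$-Lipschitz on $\B(0,1)$. So $|Q|\ge c$ on $\B(t,c_0)$, where $c_0=c_0(d,\ell)\le1/4$.

By \eqref{count}, at least $cnh^d$ indices $j\in I_2\setminus\{i\}$ have $X_j$ within $c_0h/2$ of $(ht,f(ht))$. These indices lie in $J_k$ and satisfy $\|t_j-t\|\le c_0/2+5\sqrt\gamma\le c_0$. For them $\K(t_j)\ge1/4$. Hence $\sum_j\K(t_j)Q(t_j)^2\ge cnh^d$, that is,
\[
\lambda_{\min}(G)\ge cnh^d.
\]
In particular, the minimizer $P_{k+1}$ is unique.

By the normal equations, the coefficients of $(P_{k+1}-P^*)(h\,\cdot)$ are obtained by applying $G^{-1}$ to the family of vectors
\[
S_\alpha=\sum_{j\in J_k}\phi_\alpha(t_j)\big(R_{P_k,j}(z_j^{(k)})-P^*(z_j^{(k)})\big).
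\]
In $S_\alpha$, first replace the bracket by $\xi_j$, using \eqref{response}. Then replace $t_j$ by $x_j/h$, using the Lipschitz property of $\phi_\alpha$. Finally, apply Lemma~\ref{lem_oracle}. Since $|J_k|\le Cnh^d$ by \eqref{count}, we obtain
\[
\|S_\alpha\|\le Cnh^d\Big(\sqrt\gamma\,\eta+\frac{M(4\delta+\eta)}h+h^\beta\Big)\le Cnh^d\sqrt\gamma\,\eta,
\]
where the last step is \eqref{scales}. Therefore
\[
\|P_{k+1}-P^*\|_{h_{k+1}}\le\|P_{k+1}-P^*\|_h\le C\sqrt\gamma\,\eta\le\eta_{k+1}.
\]
It follows that $\|P_{k+1}-P_k\|_h\le2\eta$, so $P_{k+1}$ is retained. This proves \eqref{induction}.

The algorithm may continue past $k_*$. Whatever it does there, \eqref{telescope} and \eqref{induction} give
\begin{equation}\label{final}
\|\widehat P_i-P^*\|_{h_k}\le B\eta_k\qquad\text{for every }k\le k_*.
\end{equation}

\paragraph{Step 4: points and projectors.}
Apply Lemma~\ref{lem_step} with $k=k_*$, $P=\widehat P_i$ and $j=i$. Let $e_s$ be the distance from $x_i$ to the $s$-th iterate of $F_{\widehat P_i,i}$. Then $e_0\le M$, and \eqref{foot} gives, by induction,
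\[
e_s\le4\delta+\eta_*+2^{-\beta s}M\le h_*/2.
\]
Since $2^{-\beta K}M\le\eta_*$, we get $\|\widehat z_i-x_i\|\le4\delta+2\eta_*$. Now \eqref{approx} and \eqref{chart} yield
\[
\|\widehat X_i-X_i\|\le C(\delta+\eta_*),\qquad
\|\widehat\Pi_i-\Pi(X_i)\|\le\|\nabla\widehat P_i(\widehat z_i)-\nabla f(x_i)\|\le C(\delta+\eta_*/h_*).
\]
These are the last two bounds of the theorem.

\paragraph{Step 5: the Hausdorff distance.}
By \eqref{count}, every point of $\M^*$ is within $C_0\rho$ of some $X_j$. Together with Step~4 and \eqref{scales}, this gives
\begin{equation}\label{cover}
\sup_{x\in\M^*}\min_j\|x-\widehat X_j\|\le C\sqrt\gamma\,h_*,\qquad\max_i\|\widehat X_i-Y_i\|\le C\sqrt\gamma\,h_*.
\end{equation}

Let $y=(z,\widehat P_i(z))$ belong to the $i$-th set in \eqref{mhat}. Let $k\le k_*$ be the largest index with $\|z\|\le h_k$. By \eqref{final} and \eqref{approx}, $y$ is within $C\eta_k$ of $\M^*$. Hence $\min_j\|y-\widehat X_j\|\le C\sqrt\gamma\,h_k$. If $k<k_*$, then $\|z\|>h_k/2$, and so $\|y-\widehat X_i\|\ge(1/2-C\sqrt\gamma)h_k$. This contradicts \eqref{mhat}. Thus $k=k_*$, and $y$ is within $C\eta_*$ of $\M^*$.

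Conversely, let $x\in\M^*$. Let $\widehat X_i$ be the nearest of the estimated points and put $r=\|x-\widehat X_i\|$. By \eqref{cover}, $\|x-Y_i\|\le h_*$. So \eqref{approx} provides $y\in\Gamma_i$ with $\|y-x\|\le s$, where $s=C\eta_*$. If $r\le3s$, then $x$ is within $3s$ of $\widehat X_i\in\widehat\M$. Otherwise
\[
\|y-\widehat X_i\|\le r+s\le2(r-s)\le2\min_j\|y-\widehat X_j\|,
\]
so $y\in\widehat\M$. Hence $d_H(\widehat\M,\M^*)\le C\eta_*\lesssim\rho^\beta$. \qed

\subsection{Proof of Theorem \ref{th_id}}\label{sec_id}

In the proofs of the lower bounds, $c$ and $C$ depend only on $d$ and $\beta$. They do not depend on the small constants $c_1,c_2$ introduced below, until those are fixed. All our manifolds are perturbations of a fixed hypersurface. We use the following variant of \citet[Proposition 1]{al19}, where norms on $\Sc$ refer to a fixed finite atlas.

\begin{Lem}\label{lem_perturb}
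Let $\Sc\subset\R^{d+1}$ be a closed connected smooth hypersurface of reach at least $2$, and let $Z$ have a smooth positive density on $\Sc$. There is $c_*>0$ such that, for every smooth $g:\Sc\to\R^{d+1}$ with $\|g\|_{\C^\beta}\le c_*$, the map $\mathrm{id}+g$ is an embedding. Its image and the point $Z+g(Z)$ satisfy {\rm(A1)} and {\rm(A2)}, and the density is Lipschitz. All constants are independent of $g$.
\end{Lem}

We first take $d=1$ and identify $\R^2$ with $\mathbb C$. Put
\[
k=\lceil16/\rid\rceil,\qquad\mu=c_1k^{-\beta}/M.
\]
Since $M\le\rid<1$ and $\rid^{\beta+1}\le M^2$, we have
\begin{equation}\label{mu}
kM\le17,\qquad\mu\le c_1,\qquad\mu/k\le c_1\rid^{\beta+1}/M\le c_1M.
\end{equation}
In Step~3 we choose a number $m\in[M/20,M/8]$ and a smooth function $a$ of period $2\pi/k$ with
\begin{equation}\label{a}
\max a'=\mu,\qquad\min a'=-\mu,\qquad|a^{(j)}|\le C\mu k^{j-1}\quad(0\le j\le\ell+2).
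\end{equation}

\paragraph{Step 1: two descriptions of one law.}
Let $\varphi$ be uniform on $\R/2\pi\mathbb Z$. Given $\varphi$, let $\sigma=\pm1$ with probabilities $(1\pm a'(\varphi))/2$. Define
\[
\vartheta=\varphi+\sigma a(\varphi),\qquad Y=(2+\sigma m)e^{\ii\vartheta}.
\]
The map $\varphi\mapsto\varphi\pm a(\varphi)$ is a diffeomorphism of the circle with derivative $1\pm a'$. So $\vartheta$ is uniform and $\sigma$ is a fair sign independent of $\vartheta$. The first model is
\[
\M^\circ=\{|z|=2\},\qquad X^\circ=2e^{\ii\vartheta},\qquad\eps^\circ=\sigma me^{\ii\vartheta}.
\]
Its noise is centered and orthogonal.

For the second model we take $X=\E(Y\mid\varphi)$, so that $\eps=Y-X$ is centered given $X$. Let
\[
U=2\cos a+\ii m\sin a,\qquad V=m\cos a+2\ii\sin a.
\]
Then $Y=e^{\ii\varphi}(U+\sigma V)$, and hence
\[
X=\zeta(\varphi):=e^{\ii\varphi}(U+a'V),\qquad\eps=(\sigma-a')e^{\ii\varphi}V.
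\]
Let $\M$ be the curve traced by $\zeta$.

By \eqref{mu} and \eqref{a}, $|V|\le m+2|a|\le M/2$, so $|\eps|\le M$. The same bounds give $|V^{(j)}|\le CMk^j$ for $j\le\ell+1$, and $|U-2|\le CM\mu$. Also,
\[
U'=\ii a'V,\qquad V'=\ii a'U.
\]
Thus $g(\varphi)=\zeta(\varphi)-2e^{\ii\varphi}$ satisfies $|g^{(j)}|\le CM\mu k^j=Cc_1k^{j-\beta}$ for $j\le\ell+1$. Interpolating between $j=\ell$ and $j=\ell+1$ gives $\|g\|_{\C^\beta}\le Cc_1$. For small $c_1$, Lemma~\ref{lem_perturb} yields (A1) and (A2), and $1\le|\zeta'|\le3$.

\paragraph{Step 2: separation.}
With the real inner product on $\mathbb C$ we have $\langle U,V\rangle=2m$. Therefore
\[
|\zeta|^2-4=4ma'-(4-m^2)\sin^2a+a'^2|V|^2.
\]
By \eqref{mu}, the last two terms are at most $Cc_1M\mu$ in absolute value. By \eqref{a}, $\E|a'(\varphi)|\ge c\mu$, and $a'$ takes both values $\pm\mu$ in each of its $k$ periods. For small $c_1$ it follows that
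\[
\E\big||X|-2\big|\ge cM\mu,\qquad\int_0^{2\pi}\big|(|\zeta|^2)'\big|\,d\varphi\ge ckM\mu.
\]
The first inequality bounds both $d_H(\M,\M^\circ)$ and $\E|X-X^\circ|$ from below. For the projectors, note that $\Pi(X)\zeta'=\zeta'$, $\Pi^\circ(X^\circ)Y=0$ and $|Y|\le3$. Hence
\[
9\,\E\|\Pi(X)-\Pi^\circ(X^\circ)\|\ge\E|\langle\zeta',Y\rangle|\ge\E|\langle\zeta',\zeta\rangle|\ge ckM\mu.
\]
Since $M\mu=c_1k^{-\beta}$ and $k\le17/\rid$, these are the three claimed bounds.

\paragraph{Step 3: the tangent part of the noise.}
It remains to choose $m$ and $a$ so that $|\Pi(X)\eps|\le Mb$. We have
\[
\zeta'=e^{\ii\varphi}\big[(1+a'^2)\ii U+2a'\ii V+a''V\big].
\]
Consequently, $|\Pi(X)\eps|\le2|W|$, where
\begin{equation}\label{W}
W=\langle\zeta',e^{\ii\varphi}V\rangle=(1+a'^2)(4-m^2)\sin a\cos a+a''|V|^2.
\end{equation}

\emph{Case $\rid>M$.} Here $\rid^{\beta+1}=M^2b$. Take $m=M/8$ and $a=(\mu/k)\sin k\varphi$. Then \eqref{a} holds, and by \eqref{mu},
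\[
2|W|\le C(\mu/k+M^2\mu k)\le C\mu/k\le Cc_1Mb\le Mb.
\]

\emph{Case $\rid=M$.} We make $W$ vanish identically. For $\lambda\in[1/(2k),1/k]$, let $\psi$ solve
\[
\psi'=\lambda^{-1}H(\psi),\qquad\psi(0)=0,\qquad H(\psi)=\Big(\frac{1-\lambda^2\mu^2\sin^2\psi}{1+\mu^2\sin^2\psi}\Big)^{1/2}\in[1/2,1].
\]
The time in which $\psi$ increases by $2\pi$ is continuous in $\lambda$ and lies in $[2\pi\lambda,4\pi\lambda]$. We may therefore fix $\lambda$ so that this time equals $2\pi/k$. Set
\[
m=\frac{2\lambda}{\sqrt{1+\lambda^2}},\qquad a=\arcsin(\lambda\mu\sin\psi).
\]
Then $m\in[M/20,M/8]$ and $(4-m^2)\lambda^2=m^2$. The function $a$ has period $2\pi/k$, and
\[
a'=\frac{\mu\cos\psi}{\sqrt{1+\mu^2\sin^2\psi}},\qquad|V|^2=m^2+(4-m^2)\sin^2a=m^2(1+\mu^2\sin^2\psi).
\]
Each further differentiation of $a'$ produces a factor $\lambda^{-1}\le2k$ and a uniformly bounded smooth function of $\psi$. This gives \eqref{a}.

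The two formulas show that $(1+a'^2)|V|^2=m^2(1+\mu^2)$ is constant. By \eqref{W}, the derivative of this product is $2a'W$. The zeros of $a'$ are isolated, so $W\equiv0$ and the noise is exactly orthogonal.

\paragraph{Step 4: higher dimensions.}
For $d\ge2$, let $w$ be uniform on the unit sphere of $\R^d$ and independent of $(\varphi,\sigma)$. Apply the map
\begin{equation}\label{lift}
z\mapsto\big((4+\operatorname{Re}z)\,w,\ \operatorname{Im}z\big)\in\R^{d+1}
\end{equation}
to $X$, $X^\circ$ and $Y$. The circle becomes a fixed hypersurface of revolution $\Sc$ of reach $2$. The curve $\M$ becomes a perturbation of $\Sc$ of $\C^\beta$ norm at most $Cc_1$, so Lemma~\ref{lem_perturb} applies.

For fixed $w$, the map \eqref{lift} is an isometry onto a plane. Each tangent space is the orthogonal sum of the tangent line in this plane and $w^\perp\times\{0\}$. Thus (A3) and the three lower bounds are preserved. \qed

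\subsection{Proof of Theorem \ref{th_lower}}

It suffices to construct models in $\R^{d+1}\subset\R^D$. By a \emph{configuration} we mean a model satisfying (A1)--(A3), possibly chosen at random, together with an i.i.d.\ sample $(X_i,Y_i)_{i\le n}$ from it. Suppose that two configurations on one probability space have the same observations $Y_1,\dots,Y_n$. By the triangle inequality, each minimax risk is at least half the expected distance between the corresponding targets.

Independent copies of the pair in Theorem~\ref{th_id} give the lower bounds $c\rid^\beta$, $c\rid^\beta$ and $c\rid^{\beta-1}$ for the three risks.

For the term $Mb$ we use purely tangential noise on a circle, as in \citet[Lemma 5]{ps22}. Let $\varphi$ be uniform and $\sigma$ an independent fair sign. Put $X=2e^{\ii\varphi}$ and $\eps=\ii\sigma Mb\,e^{\ii\varphi}$. The substitution
\[
(\varphi,\sigma)\mapsto\big(\varphi+2\sigma\arctan(Mb/2),\,-\sigma\big)
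\]
preserves the law of $(\varphi,\sigma)$ and the value of $Y$. It moves both $X$ and $\Pi(X)$ by at least $cMb$. For $d\ge2$, apply \eqref{lift}.

The terms that depend on $n$ come from two lemmas. Both use orthogonal noise only.

\begin{Lem}\label{lem_noisy}
Let $0<M\le\rst$ and let $n$ be large. Then the minimax risks for the manifold and for the points are at least $c(M\wedge\rst^\beta)$. The minimax risk for the projectors is at least $c(M\wedge\rst^\beta)/\rst$.
\end{Lem}

\begin{Lem}\label{lem_clean}
For large $n$, the minimax risks for the manifold and for the projectors are at least $c(\log n/n)^{\beta/d}$ and $c(\log n/n)^{(\beta-1)/d}$, respectively.
\end{Lem}

If $\rho=\rid$, the theorem is already proved. Otherwise $\rho=\rst>M$. Lemma~\ref{lem_noisy} then gives the bound for the points, which is trivial if $M=0$. If $\rst=(\log n/n)^{1/d}$, Lemma~\ref{lem_clean} gives the other two bounds. If not, then
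\[
M^2=\rst^{2\beta}\,\frac{n\rst^d}{\log n}\ge\rst^{2\beta},
\]
and Lemma~\ref{lem_noisy} gives them. \qed

\subsection{Proof of Theorem \ref{th_iso}}

Orthogonal centered noise and purely tangential noise both satisfy (A4). So the lower bounds follow from the constructions above, with Theorem~\ref{th_id} applied for $b=0$.

For the upper bounds, put $\widetilde\rho=C_1(M\vee\rst)$ with a large constant $C_1$. As in Step~1 of Section~\ref{sec_upper}, we may assume that $\widetilde\rho\le\gamma^2$. We absorb the tangent noise into the unobserved point. Let $\tau=\Pi(X)\eps$, and let $g_X$ be the function of Lemma~\ref{lem_graph} over the tangent space at $X$. Then $Y=\widetilde X+\widetilde\eps$, where
\[
\widetilde X=X+\tau+g_X(\tau)\in\M^*,\qquad\widetilde\eps=(I-\Pi(X))\eps-g_X(\tau).
\]
We have $\|g_X(\tau)\|\le CM^2$ and $\|\widetilde X-X\|\le2Mb$. By \eqref{variation}, by (A4), and because $\widetilde X$ is a function of $(X,\tau)$,
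\[
\|\widetilde\eps\|\le2M,\qquad\|\Pi(\widetilde X)\widetilde\eps\|\le CM^2,\qquad\|\E(\widetilde\eps\mid\widetilde X)\|\le CM^2.
\]
So $(\widetilde X,\widetilde\eps)$ satisfies \eqref{used} with $\beta=2$ and with $(2M,CM^2,\widetilde\rho)$ in place of $(M,\delta,\rho)$.

The proof of Lemma~\ref{lem_count} uses only $n\rho^d\ge\log n$, so that lemma holds with $M\vee\rst$ in place of $\rho$. Since $\|\widetilde X_j-X_j\|\le2M$, the points $\widetilde X_j$ satisfy \eqref{count} for $C_0\widetilde\rho\le r\le3\gamma$, with other constants. Steps 2--5 of Section~\ref{sec_upper} now bound the three errors, measured against $\M^*$, $\widetilde X_i$ and $\Pi(\widetilde X_i)$, by multiples of $\widetilde\rho^{\,2}$, $\widetilde\rho^{\,2}$ and $\widetilde\rho$. Replacing $\widetilde X_i$ by $X_i$ adds at most $2Mb$ to the last two. \qed

\appendix

\section{Proof of Lemma \ref{lem_graph}}\label{app_graph}

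Let $G=\Pi_T(\Psi_x-x)$. The singular values of $\nabla G(0)$ lie in $[3/4,1]$, and $\|\nabla G-\nabla G(0)\|\le1/4$ on $\B(0,1/(4\Lambda))$. By the inverse function theorem, $G$ has an inverse on $T\cap\B(0,1/(8\Lambda))$ with $\|\nabla G^{-1}\|\le2$. Differentiating the identity $\nabla G^{-1}=(\nabla G\circ G^{-1})^{-1}$ gives $\|G^{-1}\|_{\C^\beta}\le C$.

Put $g=(I-\Pi_T)(\Psi_x\circ G^{-1}-x)$. Its graph lies in $\M^*$, $g(0)=0$ and $\|\nabla g(0)\|\le4\theta/3$. The chain rule in operator norms gives $\|g\|_{\C^\beta}\le C$, with no dependence on $D$.

Choose $r_0\le\min\{1/16,1/(8\Lambda)\}$ so that $\|\nabla g\|\le1$ on $\B(0,r_0)$. The graph over this ball lies in $\B(x,1/8)$. For $y,y'\in\M^*\cap\B(x,1/8)$, inequalities \eqref{federer} and \eqref{variation} give
\[
\|(I-\Pi_T)(y-y')\|\le\Big(\frac{\|y-y'\|}2+\|y-x\|+\theta\Big)\|y-y'\|\le\frac{\|y-y'\|}2.
\]
Thus $\Pi_T$ is injective on this set. So every $y\in\M^*\cap\B(x,r_0)$ equals the point of the graph over $\Pi_T(y-x)$. \qed

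\medskip
We also verify the claim of Section~\ref{sec_model} about $\beta=2$. With $\theta=0$, the last display holds on $\M^*\cap\B(x,1/4)$ and uses only the reach. So $y\mapsto\Pi(x)(y-x)$ is an injective local diffeomorphism there, and it multiplies distances by at least $\sqrt3/2$. Its image meets $\B(0,1/8)$ in a relatively open and closed set, and hence contains this ball.

Let $\Psi_x$ be the inverse map. Then $\nabla\Psi_x(u)$ is the restriction of $\big(I-\Pi(\Psi_x(u))+\Pi(x)\big)^{-1}$ to the tangent space at $x$. By \eqref{variation}, it has norm at most $4/3$ and Lipschitz constant at most $(4/3)^3$. So $\Lambda=8$ suffices.

\section{Proof of Lemma \ref{lem_count}}

For every $s$ of the form $2^{-m}r_0$ in $[C_0\rho/4,r_0/6]$, fix an $s$-net of $\M^*$ of size at most $Cs^{-d}$. Consider the balls of radii $s$ and $5s$ around its points. Since $n\rho^d\ge\log n$, there are at most $Cn$ such balls in total.

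By \eqref{mass}, the expected number of indices $j\in I$ with $X_j$ in such a ball is of order $ns^d\ge(C_0/4)^d\log n$. For large $C_0$, the Chernoff and union bounds show that, with probability at least $1-Cn^{-\beta}$, all counts are at least two and within a factor of two of their means.

Given $x$ and $r$, choose $s\in(r/4,r/2]$ and a net point $y$ with $\|x-y\|\le s$. Then $\B(y,s)\subset\B(x,r)\subset\B(y,5s)$, and \eqref{count} follows. \qed

\section{Proof of Lemma \ref{lem_pca}}

Let $W_j=Y_j-Y_i$. All sums below are over $j\in I_1$ with $\|W_j\|\le\gamma$. By \eqref{count} there are at most $Cn\gamma^d$ terms. By \eqref{federer} and $M\le\gamma^2$, each of them has $\|(I-\Pi(X_i))W_j\|\le C\gamma^2$.

Put $A=(I-\Pi_T)\Pi(X_i)$. The two subspaces have equal dimensions, so $\|A\|=\|\Pi_T-\Pi(X_i)\|$. We have $\|AW_j\|\le\|(I-\Pi_T)W_j\|+\|(I-\Pi(X_i))W_j\|$. Since $T$ minimizes $\sum\|(I-\Pi_T)W_j\|^2$, it follows that
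\[
\sum\|AW_j\|^2\le4\sum\|(I-\Pi(X_i))W_j\|^2\le Cn\gamma^{d+4}.
\]

Let $w$ be a unit leading right singular vector of $A$, tangent to $\M^*$ at $X_i$. Then $\|AW_j\|\ge\|A\|\,|\langle w,W_j\rangle|$. By Lemma~\ref{lem_graph}, some $x\in\M^*$ is within $C\gamma^2$ of $X_i+\gamma w/2$. By \eqref{count}, at least $cn\gamma^d$ indices $j\in I_1$ have $X_j\in\B(x,\gamma/8)$. For them $\|W_j\|\le\gamma$ and $\langle w,W_j\rangle\ge\gamma/4$. Hence $c\|A\|^2n\gamma^{d+2}\le Cn\gamma^{d+4}$. \qed

\section{Proof of Lemma \ref{lem_step}}

Taylor's formula gives $\|f-P^*\|+h\|\nabla f-\nabla P^*\|\le Ch^\beta$ on $\B(0,3h)$. With $\|P-P^*\|_h\le B\eta$ and \eqref{scales}, this proves \eqref{approx}.

Next, $\|x_j\|\le2h+M$, so both $x_j$ and $z$ lie in $\B(0,3h)$. By \eqref{approx} and \eqref{chart},
\[
\|\nabla P(z)-\nabla f(x_j)\|\le C(\eta/h+e),\qquad\|P(z)-f(x_j)\|\le C(\eta+e),\qquad\|\nabla P(z)\|\le C\sqrt\gamma.
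\]
Since $u_j=x_j+\eps_j'$ and $v_j=f(x_j)+\eps_j''$, we have
\[
F_{P,j}(z)-x_j=\big[\eps_j'+\nabla f(x_j)^\top\eps_j''\big]+\big(\nabla P(z)-\nabla f(x_j)\big)^\top\eps_j''+\nabla P(z)^\top\big(f(x_j)-P(z)\big).
\]
The inner product of the bracket with a unit vector $w\in T$ equals that of $\eps_j$ with the tangent vector $(w,\nabla f(x_j)w)$. So the bracket has norm at most $2\delta$. The other two terms are together at most $C\sqrt\gamma(\eta+e)$, because $M\le\gamma h$. This proves \eqref{foot}.

Similarly,
\[
R_{P,j}(z)-f(z)-\xi_j=\big[f(x_j)-f(z)-\nabla f(x_j)(x_j-z)\big]+\big(\nabla f(x_j)-\nabla P(z)\big)(u_j-z).
\]
The bracket is at most $Ce^2$, and $\|u_j-z\|\le M+e$. So the right-hand side has norm at most $C(\eta/h+e)(M+e)$. If $e\le4\delta+\eta$, then \eqref{scales} gives
\[
\frac\eta h(M+e)\le6\sqrt\gamma\,\eta,\qquad e(M+e)\le20M\delta+\eta(9M+\eta)\le C\sqrt\gamma\,\eta.
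\]
Adding $\|f(z)-P^*(z)\|\le Ch^\beta\le C\sqrt\gamma\,\eta$, we obtain \eqref{response}. \qed

\section{Proof of Lemma \ref{lem_oracle}}\label{app_oracle}

Fix $i$, $k$ and $\alpha$, and let $h=h_k$. Condition on $X_1,\dots,X_n$ and on $\eps_j$ for $j\in I_1\cup\{i\}$. This determines the event \eqref{count}, the subspace $T$, the function $f$ and the points $x_j$.

Only indices with $\|x_j\|\le h$ contribute to the sum. If $\|X_j-Y_i\|\le3\gamma$ and $\|x_j\|\le h$, then $\|f(x_j)\|\le M+C\gamma(h+M)$, and so $\|Y_j-Y_i\|\le2h$. Thus the sum may be taken over
\[
J=\{j\in I_2\setminus\{i\}:\|X_j-Y_i\|\le3\gamma,\ \|x_j\|\le h\}.
\]
This set is fixed by the conditioning, and $|J|\le Cnh^d$.

Call the sum $S$. Its terms are conditionally independent and have norm at most $2M$. With all expectations conditional, \eqref{used} gives $\|\E S\|\le2|J|\rho^\beta$, and $\E\|S-\E S\|\le2M\sqrt{|J|}$. By the bounded differences inequality,
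\[
\p\big(\|S-\E S\|>2M\sqrt{|J|}\,(1+t)\big)\le e^{-t^2/2}.
\]
Take $t=\sqrt{2(\beta+2)\log n}$. Outside this event,
\[
\|S\|\le C\big(nh^d\rho^\beta+M\sqrt{nh^d\log n}\big)\le Cnh^{d+\beta},
\]
because $M^2\log n\le nh^{2\beta+d}$. A union bound over at most $Cn\log n$ triples $(i,k,\alpha)$ finishes the proof. \qed

\section{Proofs Related to Theorems \ref{th_id} and \ref{th_lower}}

\subsection{Proof of Lemma \ref{lem_perturb}}

Extend $g$ to $\R^{d+1}$ by composing it with the projection onto $\Sc$ and multiplying by a fixed cutoff. The extension has $\C^\beta$ norm at most $Cc_*$. So $\Phi=\mathrm{id}+g$ is a diffeomorphism for small $c_*$.

Let $x,y\in\Sc$, and let $v$ be the projection of $y-x$ onto the tangent space of $\Sc$ at $x$. By \eqref{federer} with $\varkappa=2$ and Taylor's formula,
\[
\|\Phi(y)-\Phi(x)-\nabla\Phi(x)v\|\le(1/4+Cc_*)\|y-x\|^2\le\tfrac12\|\Phi(y)-\Phi(x)\|^2.
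\]
The vector $\nabla\Phi(x)v$ is tangent to $\Phi(\Sc)$, so the criterion \eqref{federer} shows that $\Phi(\Sc)$ has reach at least one.

To obtain the maps $\Psi_x$, compose $\Phi$ with the graph parametrizations of $\Sc$ over its tangent spaces. Then make a linear change of variables, close to the identity, so that the differential at $0$ is isometric. The new density is the old one divided by the tangential Jacobian of $\Phi$. This Jacobian lies in $[1/2,2]$ and is uniformly Lipschitz. \qed

\subsection{Proof of Lemma \ref{lem_noisy}}\label{app_noisy}

We use many disjoint bumps, as in \citet{stone82}, \citet{kz15} and \citet{ps22}. Fix a closed connected smooth hypersurface $\Sc$ of reach at least $2$ that contains $[-1,1]^d\times\{0\}$. A dilated boundary of a smooth convex body with a flat face will do. Let $Z$ be uniform on $\Sc$.

For small $h$, choose $N\ge ch^{-d}$ disjoint cells $z_k+[-h,h]^d$ in the flat part. Each cell has the same probability $v$, a constant multiple of $h^d$. In the $k$-th cell we use the coordinate $t=(z-z_k)/h$. Let $\chi$ be smooth, equal to $1$ on $\B(0,1/2)$, and supported in $\B(0,3/4)$.

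\paragraph{The models.}
Take $h=\rst$, $A=c_2(M\wedge h^\beta)$ and $\psi(t)=\chi(t)(1+t_1)$. Let $\omega_1,\dots,\omega_N$ be independent fair bits. Let $f$ equal $A\omega_k\psi(t)$ in the $k$-th cell and zero elsewhere. Put $X=Z+f(Z)e_{d+1}$. Since $\|f\|_{\C^\beta}\le Cc_2$, Lemma~\ref{lem_perturb} applies.

Let $\xi$ be independent of $Z$, with density $\cos^2(\pi\xi/2)$ on $[-1,1]$. If $Z$ lies in a cell, set
\[
\eps=\tfrac12M\xi\,(-\nabla f(Z),1),
\]
and set $\eps=0$ otherwise. This noise is centered, orthogonal and bounded by $M$.

\paragraph{One observation.}
Rescale the horizontal coordinates by $h$ and the vertical one by $M/2$. If $\omega_k=0$, an observation from the $k$-th cell is $(t,\xi)$. Call its density $q_0$. If $\omega_k=1$, the observation is
\[
\Phi(t,\xi)=\Big(t-\frac{MA}{2h^2}\,\xi\,\nabla\psi(t),\ \xi+\frac{2A}M\psi(t)\Big).
\]
Call its density $q_1$.

Multiply $\Phi-\mathrm{id}$ by a cutoff in $\xi$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. This does not change $q_1$. Since $M\le h$, the map $\Phi-\mathrm{id}$ and its differential are bounded by $CA/M\le Cc_2$. So $\Phi$ is a diffeomorphism of the box $[-1,1]^d\times[-2,2]$.

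On this box $\sqrt{q_0}$ is Lipschitz. The change of variables formula therefore gives $|\sqrt{q_1}-\sqrt{q_0}|\le CA/M$. Hence, for $E=\B(0,1/4)\times[-1/2,1/2]$ and small $c_2$,
\begin{equation}\label{affinity}
\int\sqrt{q_0q_1}\ge e^{-C(A/M)^2},\qquad\int_E\sqrt{q_0q_1}\ge c.
\end{equation}

\paragraph{The coupling.}
Condition on the cell containing each $Z_i$, and let $n_k$ be the number of points in the $k$-th cell. For large $n$, the condition $1\le n_k\le8nv$ fails with probability at most $e^{-nv}+1/8\le1/4$. So, with probability at least $1/2$, it holds for at least half of the cells.

For such a cell, consider the measure $q_0^{\otimes n_k}\wedge q_1^{\otimes n_k}$, restricted to the event that the first observation lies in $E$. Let $\pi_k$ be its mass. The Cauchy--Schwarz inequality and \eqref{affinity} give
\[
\pi_k\ge\frac12\Big(\int_E\sqrt{q_0q_1}\Big)^2\Big(\int\sqrt{q_0q_1}\Big)^{2n_k-2}\ge c\,e^{-Cnh^d(A/M)^2}\ge c\,n^{-Cc_2^2}.
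\]
The last step uses $nh^d(A/M)^2\le c_2^2\log n$, which holds for either value of the maximum defining $\rst$. Since $N\ge c(n/\log n)^{d/(2\beta+d)}$, we have $\sum_k\pi_k\ge1$ for small $c_2$ and large $n$.

Mark each such cell with probability $\pi_k$, independently of the other cells and of the bits. In a marked cell, draw the observations from the normalized common measure above. In an unmarked cell, draw them from the normalized remainder of $q_{\omega_k}^{\otimes n_k}$. This produces the correct law. Reversing the bits of all marked cells preserves the joint law of bits and observations, so it yields a second configuration with the same observations.

With probability at least $(1-e^{-1})/2$, some cell is marked. Consider its first observation. In both configurations the corresponding unobserved point has $\|t\|\le1/2$. In one configuration it lies at height $0$ on a horizontal piece of the manifold. In the other it lies at height at least $A/2$ on a piece of slope $A/h$.

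So the points differ by at least $A/2$, and the projectors differ by at least $cA/h$. A normal segment shorter than the reach realizes the distance to the manifold, so the Hausdorff distance is also at least $A/2$. \qed

\subsection{Proof of Lemma \ref{lem_clean}}

We tilt the manifold around an isolated sample point. \citet{al19} also condition on the base point in their lower bound for tangent spaces.

Use the cells of Appendix~\ref{app_noisy} with $h=(c_2\log n/n)^{1/d}$, and take $A=c_2h^\beta$ and $\eps=0$. In the $k$-th cell let $f=A\chi(t)(\tau_k+\omega_kt_1)$. Here the $\omega_k$ are fair bits, the $\tau_k$ are uniform on $[-1,1]$, and all of them are independent. Put $X=Z+f(Z)e_{d+1}$. Lemma~\ref{lem_perturb} applies again.

Let $S$ be the number of cells that contain exactly one $Z_i$. Then
\[
\E S=Nnv(1-v)^{n-1}\ge cn^{1-Cc_2},\qquad\E S(S-1)\le\frac{(\E S)^2}{(1-v)^2}.
\]
Hence $\p(S>0)\ge(\E S)^2/\E S^2\ge1/2$ for small $c_2$ and large $n$.

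If $S>0$, let $k$ be the first such cell and let $t$ be the position of its point. With conditional probability at least $c$, we have $\|t\|\le1/2$ and $|\tau_k+\omega_kt_1|\le1/2$. On this event make the substitution
\[
(\omega_k,\tau_k)\mapsto\big(1-\omega_k,\ \tau_k+(2\omega_k-1)t_1\big),
\]
and otherwise change nothing. Given $Z_1,\dots,Z_n$, this is a measure-preserving involution. It leaves $\tau_k+\omega_kt_1$ unchanged, and hence it leaves all observations unchanged.

Over $\B(0,1/2)$ the two manifolds are flat, with slopes $0$ and $A/h$. So their projectors at the sample point differ by at least $cA/h$. At one of the positions $\pm e_1/4$ their heights differ by at least $A/4$. As before, this bounds the Hausdorff distance from below. \qed

\end{document}
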